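# A characterization of $L^p$-spectral multipliers for the Laplacian on the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Delta_0$ be the Laplace–Beltrami operator of the Heisenberg group $H_n$, $n\ge2$, and let $1<p<2(2n-1)/(2n+1)$. We prove that the operators $m(\tau\sqrt{\Delta_0})$, $\tau>0$, are uniformly bounded on $L^p$ if and only if $m(|\xi|)$ is a Fourier multiplier of $L^p(\mathbb R^{2n+1})$. Every such $m$ is also a multiplier for the sub-Laplacian $L$. The converse fails: the Bochner–Riesz means of $L$ are $L^p$-bounded at the critical index. The proofs rest on a local smoothing estimate without loss, which also gives an endpoint multiplier theorem for the Hodge Laplacian on 1-forms.

## Introduction

The Heisenberg group $H_n$ carries two natural Laplacians on functions: the sub-Laplacian $L$ and the Laplace–Beltrami operator $\Delta_0=L-T^2$, where $T$ is the central derivative. Up to automorphisms, the multiples $\tau^2\Delta_0$ are the Laplacians of all left-invariant, $U(n)$-invariant Riemannian metrics. They degenerate to the Laplacian of $\mathbb R^{2n+1}$ as $\tau\to0$, and to $L$ as $\tau\to\infty$.

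Hebisch [H] and Müller and Stein [MSt1] proved that Mihlin–Hörmander multipliers of order greater than $n+\frac12$ give $L^p$-bounded functions of $L$. Müller, Peloso and Ricci obtained the same for $\Delta_0$ and the Hodge Laplacian $\Delta_1$ [MPR1], and later for forms of every degree [MPR2]. Müller and Seeger [MSe] sharpened the condition for $L$ by means of endpoint fixed-time wave estimates. Recently Müller, Niedorf, Seeger and Stovall [MNSS] have derived from a square function estimate multiplier and Bochner–Riesz theorems for $L$ in which the smoothness depends on $p$.

All these are sufficient conditions. In $\mathbb R^d$, $d\ge4$, Heo, Nazarov and Seeger [HNS] found a necessary and sufficient condition for radial multipliers when $1<p<2(d-1)/(d+1)$. Denson [D] has an analogue on spheres, for compactly supported multipliers. We know of no such result on a non-abelian nilpotent group.

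Our main result is Theorem 4.3. Fix $\phi\in C_c^\infty(\frac12,2)$ with $\sum_l\phi(2^{-l}\xi)=1$ for $\xi>0$, write $\langle t\rangle=1+|t|$, and set
$$
\|m\|_{\mathcal M_p}=\sup_{\tau>0}\Big(\int_{\mathbb R}\big|\widehat{\phi\, m(\tau\cdot)}(t)\big|^p\langle t\rangle^{n(2-p)}\,dt\Big)^{1/p},\qquad p_n=\frac{2(2n-1)}{2n+1}.
$$
For $n\ge2$ and $1<p<p_n$, the following conditions are equivalent:

1. the operators $m(\tau\sqrt{\Delta_0})$, $\tau>0$, are uniformly bounded on $L^p(H_n)$;
2. $m(|\xi|)$ is a Fourier multiplier of $L^p(\mathbb R^{2n+1})$;
3. $\|m\|_{\mathcal M_p}<\infty$.

They imply that $m(\sqrt L)$ is bounded on $L^p$. However, $L$ has strictly more multipliers than the Euclidean Laplacian. We show in Theorem 5.2 that $(1-L)_+^\delta$ is bounded on $L^p$ if and only if $\delta\ge(2n+1)(\frac1p-\frac12)-\frac12$, *equality included*. In $\mathbb R^{2n+1}$ the case of equality fails [Hz]. Theorem 6.1 is the application to $\Delta_1$. The range $p>p_n'$ follows in each case by duality.

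The analytic core is Theorem 3.3, a space-time wave estimate which is global in time and uniform in the metric. Several ideas in its proof come from earlier work:

- the representation of the wave kernel through Mehler's formula is that of [MSt2, MSe];
- its decomposition into plates follows [SSS];
- the decomposition by density is that of [HNS], adapted to variable coefficients in [LS].

The summation over frequencies in Section 4 follows [PRS]. The new difficulties are that the geometry changes with both the time and the central frequency, and that waves refocus on the centre. We let the height of the basic cells grow with time, and we cut time into intervals on which there is no refocusing.

We do not treat $n=1$ or $p_n\le p\le p_n'$. For $L$ and $\Delta_1$ we do not obtain a full characterization.

## 1. The Laplacians and their heat kernels

Throughout, $n\ge2$. The inequality $p<p_n$ means that $\frac1p-\frac12>\frac1{2n-1}$. Fourier transforms are normalized by $g(\xi)=\int\hat g(t)e^{it\xi}dt$.

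We write $x=(z,u)\in\mathbb C^n\times\mathbb R$, with product $(z+z',u+u'+\frac12\operatorname{Im}\bar z\cdot z')$. Let $X_j,Y_j,T$ be the standard left-invariant vector fields, $L=-\sum(X_j^2+Y_j^2)$ and $D=-iT$. We fix a real $\alpha$ with $|\alpha|<n$ and consider
$$
\mathcal L=\mathcal L_\kappa=L+\kappa D^2-\alpha D,\qquad \kappa\ge0 .
$$
The automorphic dilation by $\tau$ conjugates $\tau^2\mathcal L_\kappa$ to $\mathcal L_{\kappa/\tau^2}$. *All implicit constants are independent of $\kappa$.*

The convolution kernel $K$ of $F(L,D)$ satisfies [T]
$$
\|K\|_2^2=c\int\sum_{\nu\ge0}\big|F\big((2\nu+n)|\lambda|,\lambda\big)\big|^2\binom{\nu+n-1}{n-1}|\lambda|^n\,d\lambda .\tag{1.1}
$$
In particular $\mathcal L$ has absolutely continuous spectrum, and $\mathcal L\ge(n-|\alpha|)|D|+\kappa D^2$.

For $\Lambda\ge0$, let $d_\Lambda$ be the control distance of $X_j,Y_j,\Lambda T$, and let $B_R^\Lambda$ be its ball of radius $R$ about the origin. Then
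$$
d_\Lambda(0,x)\simeq|z|+\min\big(|u|/\Lambda,|u|^{1/2}\big),\qquad |B^\Lambda_R|\simeq R^{2n+1}(\Lambda+R).\tag{1.2}
$$
These metrics are uniformly doubling. If $R\lesssim\Lambda$, then $B_R^\Lambda$ is comparable to the box $\{|z|\le R,\ |u|\le R\Lambda\}$.

Let $\Lambda_0$ be the least power of 2 which is at least $\max(1,\sqrt\kappa)$. Let $\Lambda\ge\Lambda_0$ and $\chi\in C_c^\infty(\mathbb R)$. By Mehler's formula [T], for $\operatorname{Re}\zeta>0$ the kernel of $e^{-\zeta\mathcal L}\chi(\Lambda D)$ is
$$
c\int\chi(\Lambda\lambda)\,e^{-\zeta(\kappa\lambda^2-\alpha\lambda)}\Big(\frac\lambda{\sinh\lambda\zeta}\Big)^n\exp\Big(i\lambda u-\frac{|z|^2}4\lambda\coth\lambda\zeta\Big)d\lambda.\tag{1.3}
$$
For $\zeta=1-is$ and $|\lambda|\lesssim1$, direct computation gives
$$
\Big|\frac{\sinh\lambda\zeta}\lambda\Big|\simeq1+\Big|\frac{\sin\lambda s}\lambda\Big|,\qquad \operatorname{Re}(\lambda\coth\lambda\zeta)\simeq\Big|\frac{\sinh\lambda\zeta}\lambda\Big|^{-2}.\tag{1.4}
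$$

Given $\psi\in C_c^\infty(0,\infty)$, we put $U_t=e^{it\sqrt{\mathcal L}}\psi(\sqrt{\mathcal L})$, and we call $K_t$ the kernel of $U_t\chi(\Lambda D)$. Estimates for $K_t$ will be uniform in $\Lambda$, and in $\psi,\chi$ ranging over bounded sets of test functions.

**Lemma 1.1.** *For every $M$ there is $C_M$ such that $K_t$, the kernel of $e^{-(1-it)\mathcal L}\chi(\Lambda D)$, and their derivatives by $X_j,Y_j,\sqrt\kappa\,T$ are*
$$
O\big(\langle t\rangle^{C_M}\Lambda^{-1}(1+|z|+|u|/\Lambda)^{-M}\big).
$$

*Proof.* In (1.3), with $\zeta=1-it$, take $\Lambda\lambda$ as the variable. By (1.4) the Gaussian factor is at most $\exp(-c|z|^2/\langle t\rangle^2)$. Since $\kappa\le\Lambda^2$, each derivative of the amplitude costs at most a power of $\langle t\rangle(1+|z|)$. Integration by parts gives the bound for the heat kernel.

For $K_t$, write $U_t=\int\hat G(s)e^{-(1-is)\mathcal L}ds$ with $G(\xi)=e^\xi e^{it\sqrt\xi}\psi(\sqrt\xi)$. The absolute moments of $\hat G$ grow polynomially in $t$. ∎

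We fix an even $\chi_0\in C_c^\infty(\mathbb R)$, equal to 1 on an interval so large that $U_t\chi_0(\Lambda_0D)=U_t$. Thus Lemma 1.1 applies to $U_t$ itself.

## 2. Concentration of the wave kernel

Let $t\ge1$. We consider two cases:

- **(S)** $t\le c_0\Lambda$, where $c_0>0$ is small and depends only on the supports of $\psi$ and $\chi$;
- **(L)** $t\gtrsim\Lambda$, and $\chi$ vanishes near the origin.

Let $1\le R\lesssim\min(t,\Lambda)$, and let $J\subset[t,4t]$ be an interval of length at most $R$. Set
$$
V=t\min(t,\Lambda)^{2n-1},\qquad K^*(x)=\sup\big\{|K_{t'}(yxy')|:\ t'\in J,\ y,y'\in B_R^\Lambda\big\}.
$$

**Proposition 2.1.** (i) *In both cases $\int K^*\lesssim R^{2n+2}V^{1/2}$. In case* (S), *$\int K^*\lesssim R^{3/2}t^n$.*

(ii) *For every $\gamma>1$ and every $M$ there is a set $E$ such that*
$$
|E|\lesssim R^\gamma\Lambda V,\qquad \int_{H_n\setminus E}K^*\lesssim R^{-M}V^{1/2}.
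$$

*Proof.* Up to a negligible term, we shall dominate $K^*$ by a sum $\sum_Ic_IW_I^{-M}$. Here $M$ is arbitrary, $W_I\ge1$, and
$$
|\{W_I\le s\}|\lesssim s^{2n+1}v_I\qquad(s\ge1).\tag{2.1}
$$

Let $t'\in J$. Fourier inversion and stationary phase give
$$
e^\xi e^{it'\sqrt\xi}\psi(\sqrt\xi)=\int\big(t'^{1/2}e^{it'/4s}a(s)+e(s)\big)e^{it's\xi}\,ds,
$$
where $a$ stays in a bounded subset of $C_c^\infty(0,\infty)$ and $|e(s)|\lesssim t^{-M}\langle s\rangle^{-M}$ for every $M$. By Lemma 1.1, the term $e$ contributes $O(R^{-M})$ to $\int K^*$, for every $M$. We discard it.

In the other term we insert (1.3) with $\zeta=1-it's$, and we change variables to $\sigma=1/s$, $\theta=t's\lambda$. Put
$$
\lambda=\frac{\sigma\theta}{t'},\qquad w=\lambda-i\theta,\qquad g=\frac\lambda{\sinh w},\qquad\Phi_0(\theta)=\frac{t'^2}4+\kappa\theta^2+\theta u .
$$
The kernel becomes
$$
t'^{-1/2}\iint e^{i\sigma\Phi_0(\theta)/t'}\,g^n\exp\big(-\tfrac14|z|^2g\cosh w\big)\,a_1(\sigma,\theta)\,d\sigma\,d\theta,\tag{2.2}
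$$
where $a_1=c\,\sigma^{-1}a(1/\sigma)\chi(\Lambda\lambda)e^{-\kappa\lambda^2+\alpha\lambda-i\alpha\theta}$.

On the support of $a_1$ we have $\sigma\simeq1$ and $|\theta|\lesssim t/\Lambda$. Moreover $|\theta|\le1$ in case (S), by the choice of $c_0$, and $|\theta|\simeq t/\Lambda$ in case (L). Also $|\partial_\sigma^j\partial_\theta^ka_1|\lesssim(1+\Lambda/t)^k$. With $\varrho(\theta)=t\,|\sin\theta/\theta|$, (1.4) says that
$$
|g|\simeq(1+\varrho)^{-1},\qquad\operatorname{Re}(g\cosh w)\simeq(1+\varrho)^{-2}.
$$
We have $\varrho\simeq t$ in case (S), and $\varrho\simeq\Lambda|\sin\theta|$ in case (L).

We now partition the range of $\theta$. In case (L) we set aside intervals of length $\simeq R/\Lambda$ about the multiples of $\pi$, and call them *singular*. There are $O(t/\Lambda)$ of them, and $\varrho\lesssim R$ on them. On the rest of the range, and on the whole range in case (S), we have $R\lesssim\varrho\lesssim\min(t,\Lambda)$. We cover this part by boundedly overlapping *regular* intervals $I$, with centre $\theta_I$ and half-length
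$$
\eta=c\,(Rr)^{1/2}/\Lambda,\qquad\text{where } r=\varrho(\theta_I).
$$
Since $\eta\lesssim cr/\Lambda$, for small $c$ we have $\varrho\simeq r$ on $I$. We split (2.2) by a partition of unity that is smooth at the scale of each interval, and we call $K^I$ the pieces.

*Regular intervals.* We use the identity
$$
g\cosh w=i\lambda\cot\theta+q,\qquad q=-ig\,\frac{\sinh\lambda}{\sin\theta},
$$
and put $\Phi(\theta)=\Phi_0(\theta)-\frac14|z|^2\theta\cot\theta$. The first two exponentials in (2.2) combine into $e^{i\sigma\Phi/t'}e^{-|z|^2q/4}$, and $\operatorname{Re}q\simeq r^{-2}$.

Write $\theta=\theta_I+\eta\omega$, $|\omega|\le1$. All derivatives of $g$ and of $\sinh\lambda/\sin\theta$ in $(\sigma,\omega)$ are $O(1/r)$. In case (L) this holds because $|\sinh w|\simeq|\sin\theta|\simeq r/\Lambda$, while the derivatives of $w$ and $\theta$ are $O(r/\Lambda)$ and those of $\lambda$ are $O(1/\Lambda)$. In case (S) it follows from $g=\frac{\sigma}{\sigma-it'}\frac w{\sinh w}$ and $\frac\lambda{\sin\theta}=\frac\sigma{t'}\frac\theta{\sin\theta}$. In both cases,
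$$
|\partial_\theta^k(\theta\cot\theta)|\lesssim(t/r)(\Lambda/r)^k\quad\text{on }I.\tag{2.3}
$$
Since $\kappa\le\Lambda^2$, it follows that
$$
\big(\Phi(\theta)-\Phi(\theta_I)-\eta\omega\Phi'(\theta_I)\big)/t'
$$
and its derivatives in $\omega$ are $O\big(R(1+|z|^2/r^2)\big)$. Therefore
$$
K^I=t^{-1/2}\eta\, r^{-n}\iint e^{i(\sigma\Phi(\theta_I)+\sigma\omega\,\eta\Phi'(\theta_I))/t'}a_2(\sigma,\omega)\,d\sigma\, d\omega,
$$
with $|\partial^\beta a_2|\lesssim R^{|\beta|}e^{-c|z|^2/r^2}$. This is a Fourier transform in the variables $(\sigma,\sigma\omega)$. Hence $|K^I|\lesssim c_IW_I^{-M}$, where
$$
c_I=t^{-1/2}\eta\, r^{-n},\qquad W_I=1+\frac{|z|}r+\frac{|\Phi(\theta_I)|+\eta|\Phi'(\theta_I)|}{Rt}.
$$

Moving $t'$ in $J$ changes $\Phi$ by $O(Rt)$ and does not change $\Phi'$. Replacing $x$ by $yxy'$ changes $|z|$ by $O(R)$, $|z|^2$ by $O(Rr(1+|z|/r))$, and $u$ by $O(R\Lambda(1+|z|/r))$. By (2.3) and $\eta\Lambda\lesssim r\lesssim t$, both $\Phi(\theta_I)$ and $\eta\Phi'(\theta_I)$ then change by $O(Rt(1+|z|/r))$. So $W_I$ changes by a bounded factor, and the bound for $K^I$ survives the supremum in $K^*$.

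The map $(|z|^2,u)\mapsto(\Phi(\theta_I),\Phi'(\theta_I))$ is affine, and its Jacobian has absolute value $\theta_I^2/(4\sin^2\theta_I)=t^2/(4r^2)$. Polar coordinates in $z$ give (2.1) with $v_I=r^{2n}R^2/\eta$. Since $\sum_I\eta\lesssim t/\Lambda$, summing over the regular intervals we get
$$
\sum v_I\lesssim R\Lambda^2\sum\eta\, r^{2n-1}\lesssim R\Lambda V,\qquad \sum c_Iv_I\lesssim t^{-1/2}R^{3/2}\Lambda\sum\eta\, r^{n-\frac12}\lesssim R^{3/2}V^{1/2}.
$$

*Singular intervals.* Here we integrate by parts in (2.2) in $\sigma$ only. The $\sigma$-derivatives of $g$ and $g\cosh w$ are $O((1+\varrho)^{-1})$. So each derivative of the amplitude costs $O(R)$, after absorbing powers of $|z|/(1+\varrho)$ in the Gaussian.

As a function of $u$, $\Phi_0$ has slope $\theta$ and vanishes at $-t'^2/(4\theta)-\kappa\theta$. This point stays within $O(R\Lambda)$ of a fixed $u_I$ when $\theta\in I$ and $t'\in J$. Thus $|K^I|\lesssim c_IW_I^{-M}$ with
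$$
c_I=t^{-1/2}\frac R\Lambda,\qquad W_I=1+\frac{|z|}R+\frac{|u-u_I|}{R\Lambda},\qquad v_I=R^{2n+1}\Lambda .
$$
Again $W_I$ is stable under $x\mapsto yxy'$. As $R\lesssim\Lambda\lesssim t$, the singular intervals satisfy $\sum v_I\lesssim R\Lambda V$ and $\sum c_Iv_I\lesssim R^{2n+2}V^{1/2}$.

Now (i) follows by integration, there being no singular intervals in case (S). For (ii) take $E=\bigcup_I\{W_I\le R^\varepsilon\}$ with $(2n+1)\varepsilon=\gamma-1$. ∎

**Corollary 2.2.** *Let $F$ be supported in $x_0B_R^\Lambda\times J$, and let $G=\int_JU_{t'}\chi(\Lambda D)F(\cdot,t')\,dt'$. Then*
$$
\|G\|_1\lesssim(R^\gamma\Lambda V)^{1/2}\|G\|_2+R^{-M}V^{1/2}\|F\|_1 .
$$
*The same holds for $G=U_t\chi(\Lambda D)F$, if $F$ is a function on $H_n$ supported in $x_0B^\Lambda_R$.*

*Proof.* Use Cauchy–Schwarz on $x_0E$, and $|G(x_0x)|\le\|F\|_1K^*(x)$ elsewhere. ∎

## 3. A local smoothing estimate without loss

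Take $\psi$ real. Let $A\ge1/c_0$ be a power of 2, and let $\chi_1(\lambda)=\chi_0(\lambda)-\chi_0(2\lambda)$. For $j,k\ge0$ put
$$
\Lambda_{j,k}=2^{-k}\max(\Lambda_0,A2^j).
$$
For $2^j\le t<2^{j+1}$ we have $U_t=\sum_{k\ge0}U_t^k$, where
$$
U_t^0=U_t\chi_0(\Lambda_{j,0}D),\qquad U_t^k=U_t\chi_1(\Lambda_{j,k}D)\quad(k\ge1),
$$
and $U_t^k=0$ if $\Lambda_{j,k}<\Lambda_0$. The term $k=0$ falls under case (S). The non-zero terms with $k\ge1$ have $\Lambda_{j,k}=A2^{j-k}$ and fall under case (L).

We fix $k$ and set
$$
\Lambda_j=\Lambda_{j,k},\qquad r_j=\max(1,2^{j-k}),\qquad V_j=2^{2nj-(2n-1)k}.
$$
Then $r_j\simeq\min(2^j,\Lambda_j)$, and $V_j$ is comparable to the quantity $V$ of Section 2. Proposition 2.1 with $R=1$ gives
$$
\|U_t^k\|_{L^1\to L^1}\lesssim V_j^{1/2}.\tag{3.1}
$$
Choose intervals $J_j\subset[2^j,2^{j+1})$ of length at most $r_j$, and define
$$
S_jF=\int_{J_j}U_t^kF(\cdot,t)\,dt,\qquad SF=\sum_jV_j^{1/2}S_jF .
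$$
The constants below do not depend on $k$ or on the $J_j$.

Fix $\gamma$ with $1<\gamma<n-\frac12$, and let $b=(n+\frac12-\gamma)^{-1}$. A *$j$-ball* of radius $R$ is a set $xB_R^{\Lambda_j}\times[t-R,t+R]$. Let $\mathcal E$ be a bounded measurable set which is the union of sets $\mathcal E_j\subset H_n\times J_j$. We say that $\mathcal E$ has *density at most $\mu$*, where $\mu\ge1$, if
$$
|\mathcal E_j\cap Q|\lesssim\mu\Lambda_jR^\gamma
$$
for all $j$ and all $j$-balls $Q$ of radius $R\in[1,r_j]$.

**Lemma 3.1.** *If $\mathcal E$ has density at most $\mu$ and $|F|\le1_{\mathcal E}$, then*
$$
\|S_jF\|_2^2\lesssim\mu^b|\mathcal E_j|,\qquad\|SF\|_2^2\lesssim\mu^b\log(2\mu)\sum_jV_j|\mathcal E_j| .
$$

*Proof.* Let $K_s$ be a kernel as in case (S) with $\Lambda=\Lambda_j$, and let $1\le R\lesssim s_0$. Let $t'$ vary in an interval $J$ of length at most $R$ on which $t-t'\in[s_0,4s_0]$. Suppose that
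$$
\int_J\int_{x''B_R^{\Lambda_j}}|F|\lesssim\mu\Lambda_jR^\gamma\quad\text{for all }x''.
$$
We have $|K_{t-t'}(x^{-1}x')|\le K^*(x^{-1}x'')$ for $x''\in x'B_R^{\Lambda_j}$. Averaging over $x''$ and using Proposition 2.1(i), we get, for every $x$,
$$
\int_J\!\int|K_{t-t'}(x^{-1}x')||F(x',t')|\,dx'dt'\lesssim\frac{\mu\Lambda_jR^\gamma}{R^{2n+1}\Lambda_j}R^{\frac32}s_0^n=\mu R^{\gamma+\frac12-n}\Big(\frac{s_0}R\Big)^n.\tag{3.2}
$$

Expand $\|S_jF\|_2^2$ as a double integral in $t,t'$. By Cauchy–Schwarz, the region $|t-t'|\le2\mu^b$ contributes $O(\mu^b|\mathcal E_j|)$. Elsewhere $1<|t-t'|\le r_j$, which forces $r_j\le c_0\Lambda_j$. So $(U^k_{t'})^*U_t^k$ falls under case (S), whatever $k$ is. By (3.2) with $s_0=R$, this region contributes at most a constant times
$$
|\mathcal E_j|\sum_{R\ge\mu^b\ \text{dyadic}}\mu R^{\gamma+\frac12-n}\lesssim\mu^b|\mathcal E_j| ,
$$
by the choice of $b$. This is the first bound.

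If $k\ge1$, the functions $S_jF$ have boundedly overlapping spectral supports with respect to $D$, and the second bound follows.

Let $k=0$. The $O(\log 2\mu)$ indices with $2^j<\mu^b$, and the pairs with $|j-j'|\le1$, are handled by Cauchy–Schwarz. Suppose that $j'\le j-2$ and $R=2^{j'}\ge\mu^b$. The ball $B_R^{\Lambda_j}$ is covered by $O(\Lambda_j/\Lambda_{j'})$ translates of $B_R^{\Lambda_{j'}}$, so the hypothesis of (3.2) holds with $J=J_{j'}$. The cutoff $\chi_0(\Lambda_j\lambda)\chi_0(\Lambda_{j'}\lambda)$, as a function of $\Lambda_j\lambda$, lies in a bounded set of test functions. Taking $s_0=2^{j-1}$, we find
$$
V_j^{1/2}V_{j'}^{1/2}|\langle S_jF,S_{j'}F\rangle|\lesssim V_j|\mathcal E_j|\,\mu\,2^{j'(\gamma+\frac12-n)} .
$$
The sum over $j'$ is $O(\mu^bV_j|\mathcal E_j|)$. ∎

**Proposition 3.2.** *For $1\le p<p_n$,*
$$
\|SF\|_p^p\lesssim\sum_jV_j\int_{J_j}\|F(\cdot,t)\|_p^p\,dt.
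$$

*Proof.* The case $p=1$ is (3.1). By Marcinkiewicz interpolation it suffices to show, for each $p<p_n$, that
$$
\|SF\|_p^p\lesssim\Sigma:=\sum_jV_j|\mathcal E_j|\qquad\text{whenever }|F|\le1_{\mathcal E}.
$$
Now $\mathcal E$ is not subject to any density condition.

At a point of $\mathcal E_j$, let $\mathfrak d$ be the maximum of $|\mathcal E_j\cap Q|/(\Lambda_jR^\gamma)$ over the $j$-balls $Q$ centred at that point, with dyadic radius $R\in[1,r_j]$. Let $\mathcal E^1=\{\mathfrak d\le1\}$, and $\mathcal E^\mu=\{\mu/2<\mathfrak d\le\mu\}$ for $\mu=2,4,\dots$. Put $F^\mu=F1_{\mathcal E^\mu}$.

The intersection of $\mathcal E_j^\mu$ with a $j$-ball is covered by boundedly many $j$-balls of no greater radius centred in $\mathcal E^\mu_j$. Hence $\mathcal E^\mu$ has density at most $\mu$, and
$$
\|SF^\mu\|_2^2\lesssim\mu^b\log(2\mu)\,\Sigma .\tag{3.3}
$$

We claim that
$$
\|SF^\mu\|_1\lesssim\mu^{(b-1)/2}\,\Sigma.\tag{3.4}
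$$
For $\mu=1$ this is (3.1). Let $\mu\ge2$ and fix $j$. By Vitali's lemma there are disjoint $j$-balls $Q_i$, with radii $R_i\in[1,r_j]$, such that the $5Q_i$ cover $\mathcal E_j^\mu$ and $|\mathcal E_j\cap Q_i|>\frac\mu2\Lambda_jR_i^\gamma$. Consequently
$$
\sum_i\Lambda_jR_i^\gamma\le2|\mathcal E_j|/\mu,\qquad R_i^{2n+2}\gtrsim\mu .
$$
Partition $\mathcal E_j^\mu$ into sets $\mathcal F_i\subset5Q_i$. Apply Corollary 2.2, with $M=n+1$, and Lemma 3.1 to each $F1_{\mathcal F_i}$. This gives
$$
\|S_jF^\mu\|_1\lesssim V_j^{1/2}\sum_i\Big((\Lambda_jR_i^\gamma)^{1/2}(\mu^b|\mathcal F_i|)^{1/2}+\mu^{-1/2}|\mathcal F_i|\Big)\lesssim V_j^{1/2}\mu^{(b-1)/2}|\mathcal E_j| ,
$$
which proves (3.4).

By Hölder's inequality, (3.3) and (3.4) give
$$
\|SF^\mu\|_p\lesssim\mu^{\frac b2-(\frac1p-\frac12)}\log(2\mu)\,\Sigma^{1/p}.
$$
As $\gamma\to1$, $b/2$ tends to $1/(2n-1)$. So for a suitable $\gamma$ we can sum over $\mu$. ∎

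**Theorem 3.3.** *For $1\le p<p_n$, uniformly in $\kappa\ge0$,*
$$
\Big\|\int_{\mathbb R}e^{it\sqrt{\mathcal L}}\psi(\sqrt{\mathcal L})F(\cdot,t)\,dt\Big\|_p^p\lesssim\int_{\mathbb R}\|F(\cdot,t)\|_p^p\,\langle t\rangle^{n(2-p)}dt .
$$

*Proof.* The range $|t|\le1$ is covered by Lemma 1.1. Complex conjugation, which changes $\alpha$ to $-\alpha$, reduces $t\le-1$ to $t\ge1$.

For fixed $k$, cut each $[2^j,2^{j+1})$ into at most $2^k$ intervals of length $r_j$. Apply Proposition 3.2 $2^k$ times, each time with one interval for each $j$. Note that $V_j^{1-p/2}=2^{jn(2-p)}2^{-k(2n-1)(1-p/2)}$. By Hölder's inequality, the part of the operator coming from $U_t^k$ has norm
$$
O\big(2^{k/p'}\,2^{-k(2n-1)(\frac1p-\frac12)}\big)=O(2^{-k/2}).
$$
We sum over $k$. ∎

By duality and scaling we obtain, for $p_n'<q<\infty$ and $\tau\ge1$, the local smoothing estimate
$$
\big\|e^{it\sqrt{\mathcal L}}\psi(\sqrt{\mathcal L}/\tau)f\big\|_{L^q(H_n\times[0,1])}\lesssim\tau^{2n(\frac12-\frac1q)-\frac1q}\|f\|_q .
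$$
The exponent is that of $\mathbb R^{2n+1}$, with no loss of $\varepsilon$.

## 4. $L^p$-boundedness of spectral multipliers of $\Delta_0$ and $L$

In this section $1<p<p_n$ and $q=p'$. Balls refer to the distance $d=d_{\sqrt\kappa}$, and we write $B_R=B_R^{\sqrt\kappa}$. We denote by $A_Rg(x)$ the mean of $|g|$ on $xB_R$, and by $\mathsf M$ the Hardy–Littlewood maximal operator.

Let $\|h\|_{(p)}^p=\int|h|^p\langle t\rangle^{n(2-p)}dt$. Since $2n(\frac1p-\frac12)>1$, Hölder's inequality gives $\|h\|_1\lesssim\|h\|_{(p)}$.

To add up different frequencies, we need a gain for local averages.

**Lemma 4.1.** *There is $\varepsilon>0$ such that, for $1\le\rho\le\rho'$,*
$$
\Big\|A_{\rho'}\Big(\int_{|t|>\rho}h(t)U_tf\,dt\Big)\Big\|_q\lesssim\rho^{-\varepsilon}\|h\|_{(p)}\|f\|_q .
$$

*Proof.* We first show that
$$
\|U_tg\|_1\lesssim\rho^{-1}|t|^n\qquad\text{if }|t|\ge\rho\text{ and }|g|\le|B_{\rho'}|^{-1}1_{B_{\rho'}}.\tag{4.1}
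$$
We may assume that $2^j\le t<2^{j+1}$. Fix $k$ and let $R=\min(\rho,r_j)$, so that $R\gtrsim2^{-k}\rho$. Cutting $g$ into pieces, we reduce to the case $|g|\le|B_R|^{-1}1_{B_R}$.

Then $g$ is supported in $B_R^{\Lambda_j}$, and $\|g(z,\cdot)\|_1\lesssim R^{-2n}$. Hence $\|U_t^kg\|_2\lesssim\Lambda_j^{-1/2}R^{-n}$, by Plancherel's theorem in $u$. Corollary 2.2 with $\gamma=2$ gives
$$
\|U_t^kg\|_1\lesssim V_j^{1/2}R^{-1}\lesssim t^n\,2^{-k(n-\frac32)}\rho^{-1},
$$
and (4.1) follows by summation.

Now let $\mathcal K$ be an integral operator whose kernel is bounded by $|B_{\rho'}|^{-1}1_{\{d(x,y)\le\rho'\}}$. Consider
$$
F\longmapsto\int_{|t|>\rho}\langle t\rangle^nU_{-t}\mathcal K^*F(\cdot,t)\,dt
$$
as a map from $L^s(\langle t\rangle^{2n}dx\,dt)$ to $L^s(H_n)$. Its norm is $O(\rho^{-1})$ for $s=1$, by (4.1), and $O(1)$ for $p<s<p_n$, by Theorem 3.3. So it is $O(\rho^{-\varepsilon})$ for $s=p$.

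Take $F(x,t)=\langle t\rangle^{-n}\overline{h(t)}f_1(x)$ and dualize. This gives the stated bound with $\mathcal K$ in place of $A_{\rho'}$. Finally, for each given function $g$ we have $A_{\rho'}g=\mathcal Kg$ for some such $\mathcal K$. ∎

**Proposition 4.2.** *Uniformly in $\kappa\ge0$, we have $\|m(\sqrt{\mathcal L})\|_{L^p\to L^p}\lesssim\|m\|_{\mathcal M_p}$.*

*Proof.* Assume $\|m\|_{\mathcal M_p}=1$. Choose $\psi=1$ on $[\frac12,2]$, and $\tilde\psi\in C_c^\infty(0,\infty)$ equal to 1 on the support of $\psi$. Let $h_l$ be the Fourier transform of $\phi\,m(2^l\cdot)$. Then $m(\sqrt{\mathcal L})=\sum_lT_l$ strongly on $L^2$, where
$$
T_l=\int h_l(t)\,e^{it2^{-l}\sqrt{\mathcal L}}\psi(2^{-l}\sqrt{\mathcal L})\,dt .
$$
By duality and Fatou's lemma, it suffices to bound $\|g\|_q$ for a finite sum $g=\sum T_lf$, with $f\in L^2\cap L^q$.

All our estimates are uniform in $\kappa$, so they can be applied at frequency $2^l$ after a dilation. Theorem 3.3 gives $\|T_l\|_{L^q\to L^q}\lesssim1$. Let $f_l=\tilde\psi(2^{-l}\sqrt{\mathcal L})f$. Interpolation between $L^2$ and $L^\infty$, where Lemma 1.1 applies, gives $\sum_l\|f_l\|_q^q\lesssim\|f\|_q^q$.

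We use the Fefferman–Stein inequality $\|g\|_q\lesssim\|g^\sharp\|_q$, which holds on spaces of homogeneous type of infinite measure [Ma]. Thus we must estimate the mean oscillation of $g$ on each ball $B=xB_{2^{-l_0}}$.

Let $l\le l_0$. Since $T_lf=\psi(2^{-l}\sqrt{\mathcal L})T_lf$, the gradient bound of Lemma 1.1 shows that the oscillation of $T_lf$ on $B$ is $O(2^{l-l_0}\mathsf M(T_lf)(x))$. These terms contribute at most a constant times $\sup_l\mathsf M(T_lf_l)(x)$. The $L^q$-norm of this function is $O\big((\sum\|f_l\|_q^q)^{1/q}\big)=O(\|f\|_q)$.

For $l=l_0+s$ with $s\ge1$, split $T_l=T'_{l,s}+T''_{l,s}$ according as $|t|\le2^{\varepsilon_0s}$ or $|t|>2^{\varepsilon_0s}$. Here $\varepsilon_0=1/(1+C_{2n+4})$, with $C_M$ as in Lemma 1.1.

The multipliers of the $T'_{l_0+s,s}$ are uniformly bounded and have boundedly overlapping supports. So $T'=\sum_sT'_{l_0+s,s}$ is uniformly bounded on $L^2$, and the mean of $|T'(f1_{2B})|$ on $B$ is $O(\mathsf M(|f|^2)^{1/2}(x))$. By Lemma 1.1 with $M=2n+4$, on $B$ we have
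$$
|T'_{l_0+s,s}(f1_{H_n\setminus2B})|\lesssim2^s\,2^{-2s}\,\mathsf Mf(x).
$$
Both contributions have $L^q$-norm $O(\|f\|_q)$, because $q>2$.

The remaining terms contribute at most a constant times $\sum_{s\ge1}\sup_lA_{2^{s-l}}(T''_{l,s}f_l)(x)$. We replace the supremum by an $\ell^q$-norm, and apply Lemma 4.1 with $\rho=2^{\varepsilon_0s}$ and $\rho'=2^s$. The $L^q$-norm is then at most a constant times
$$
\sum_s2^{-\varepsilon\varepsilon_0s}\Big(\sum_l\|f_l\|_q^q\Big)^{1/q}\lesssim\|f\|_q .\qquad∎
$$

We can now prove the main result.

**Theorem 4.3.** *Let $n\ge2$, $1<p<p_n$ and $|\alpha|<n$. For every bounded Borel function $m$ on $(0,\infty)$,*
$$
\sup_{\tau>0}\big\|m(\tau\sqrt{\Delta_0+i\alpha T})\big\|_{L^p(H_n)\to L^p(H_n)}\simeq\big\|m(\sqrt{-\Delta_{\mathbb R^{2n+1}}})\big\|_{L^p\to L^p}\simeq\|m\|_{\mathcal M_p}.
$$
*These quantities also control the norm of $m(\sqrt{L+i\alpha T})$ on $L^p(H_n)$.*

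*Proof.* Call the three quantities $N_1,N_2,N_3$. Since $\mathcal M_p$ is dilation invariant, Proposition 4.2 gives $N_1\lesssim N_3$ and the last assertion.

Garrigós and Seeger [GS] proved that, for $1<p<2d/(d+1)$, the norm of $m(\sqrt{-\Delta})$ on the radial functions in $L^p(\mathbb R^d)$ is comparable to
$$
\sup_\tau\big\|\langle t\rangle^{(d-1)(\frac1p-\frac12)}\widehat{\phi\, m(\tau\cdot)}\big\|_{L^p(\mathbb R)}.
$$
Our range of $p$ is contained in theirs for $d=2n+1$. Hence $N_3\lesssim N_2$.

The inequality $N_2\le N_1$ is the usual transplantation argument (cf. [KST]). Averaging $m(\tau\cdot)$ over $\tau$ near 1 does not increase $N_1$, and such averages converge to $m$ boundedly almost everywhere. So we may assume that $m$ is continuous.

Conjugate $\tau^2(\Delta_0+i\alpha T)$ by the isotropic dilation $(z,u)\mapsto(\tau z,\tau u)$. As $\tau\to0$, the resulting operators converge to $-\Delta_{\mathbb R^{2n+1}}$ on its core $C_c^\infty$, hence in the strong resolvent sense. The corresponding multiplier operators then converge strongly on $L^2$, and Fatou's lemma concludes the proof. ∎

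## 5. Bochner–Riesz means of $L$ at the critical index

Now $\kappa=\alpha=0$, $1<p<p_n$, and $\beta=(2n+1)(\frac1p-\frac12)$. Take $\psi=1$ on $[\frac12,2]$, and let
$$
m_j(\xi)=\psi(\xi)\int_{2^j}^{2^{j+1}}h_j(t)\cos(t\xi)\,dt,\qquad\|h_j\|_2\le1 .
$$
In $\mathbb R^{2n+1}$, a single bump function is extremal for all the $m_j$ at once. On $H_n$, the operator $m_j(\sqrt L)$ acts most strongly on bumps of height $2^j$ in the central variable. The next lemma makes this precise. We write $*_u$ for convolution in $u$.

**Lemma 5.1.** *Let $\Gamma_j$ be the kernel of $2^{-j(n+\frac12)}m_j(\sqrt L)$, and let $s\le j$ be an integer. Let $a$ be a function on $\mathbb R$, bounded by $2^{-j-s}$ and supported in an interval of length $2^{j+s}$. If $s<0$, assume that $\int a=0$. Then*
$$
\|\Gamma_j*_ua\|_1\lesssim2^{-|s|/4}.
$$

*Proof.* The decomposition of Section 3 gives $\Gamma_j=\sum_k\Gamma_j^k$. The central frequency of $\Gamma^k_j$ is $O(2^{k-j})$, and $\|\Gamma_j^k\|_1\lesssim2^{-k(n-\frac12)}$ by (3.1).

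If $s<0$, Bernstein's inequality gives $\|\Gamma_j^k*_ua\|_1\lesssim2^{s+k}\|\Gamma_j^k\|_1$. The sum over $k$ is $O(2^s)$.

Let $0\le s\le j$. We may assume that $a$ is supported in $[0,4^j]$. The kernel of $\psi(\sqrt L)$ is a Schwartz function, and $\cos(t\sqrt L)$ has finite propagation speed [Me]. Hence $\Gamma_j*_ua$ has $L^1$-norm $O(2^{-j})$ outside a ball $B=B^0_{C2^j}$. The terms with $k>s/2$ have total $L^1$-norm $O(2^{-s/4})$.

The sum of the remaining terms has central frequency $|\lambda|\lesssim2^{s/2-j}$. The points $\xi_\nu=\sqrt{(2\nu+n)|\lambda|}$ in the support of $\psi$ are $c|\lambda|$-separated, and for them $\binom{\nu+n-1}{n-1}|\lambda|^n\lesssim|\lambda|$. By the Sobolev inequality on intervals,
$$
|\lambda|\sum_\nu|m_j(\xi_\nu)|^2\lesssim\|m_j\|_2^2+|\lambda|\,\|m_j\|_2\|m_j'\|_2\lesssim1+2^j|\lambda|\lesssim2^{s/2}.
$$
By (1.1),
$$
\Big\|\sum_{k\le s/2}\Gamma_j^k*_ua\Big\|_2^2\lesssim2^{-j(2n+1)}2^{s/2}\|a\|_2^2\lesssim2^{-s/2}|B|^{-1}.
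$$
Cauchy–Schwarz on $B$ completes the proof. ∎

**Theorem 5.2.** *Let $n\ge2$ and $1<p<p_n$.*

(i) *If $m$ is supported in $[\frac12,2]$ and belongs to the Besov space $B^\beta_{2,\infty}$, then $m(\sqrt L)$ is bounded on $L^p(H_n)$.*

(ii) *For $\delta\ge0$, the operator $(1-L)_+^\delta$ is bounded on $L^p(H_n)$ if and only if $\delta\ge\beta-\frac12$.*

*Proof.* (i) Expand the even extension of $m$ as a cosine integral. After normalization, $m=\sum_{j\ge0}2^{-j\beta}m_j$, up to a term with $0\le t\le1$ which is covered by Lemma 1.1.

Fix $s\in\mathbb Z$. For $j\ge\max(s,0)$, consider functions
$$
g_j(z,u)=\sum_{|W|=2^{j+s}}c_W(z)\,a_W(z,u).
$$
Here $W$ runs over dyadic intervals in $u$, $|a_W|\le1_W$, and $\int a_W\,du=0$ if $s<0$. We claim that, for some $\varepsilon>0$,
$$
\Big\|\sum_j2^{-j\beta}m_j(\sqrt L)g_j\Big\|_p\lesssim2^{-\varepsilon|s|}\Big(\sum_W|W|\,\|c_W\|^p_{L^p(\mathbb C^n)}\Big)^{1/p}.\tag{5.1}
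$$
To see this, fix the $a_W$ and replace $\beta$ by $(2n+1)(\zeta-\frac12)$. We obtain an analytic family of linear operators acting on $(c_W)$. For $\operatorname{Re}\zeta=1$, its $L^1$-norm is $O(2^{-|s|/4})$, by Lemma 5.1. For $\operatorname{Re}\zeta=1/p_1$ with $p<p_1<p_n$, its $L^{p_1}$-norm is $O(1)$, by Theorem 3.3 and $\|h_j\|_{p_1}\le2^{j(1/p_1-1/2)}$. Complex interpolation gives (5.1).

Let $f\in C_c^\infty(H_n)$, and let $\mathsf M_u$ be the dyadic maximal operator in $u$. For each $z$ and $\nu\in\mathbb Z$, let $\mathcal W_\nu$ be the family of maximal dyadic intervals on which the mean of $|f(z,\cdot)|$ exceeds $2^\nu$. Let $G_\nu$ be obtained from $f(z,\cdot)$ by replacing it with its mean on each $W\in\mathcal W_\nu$. Then
$$
f=\sum_\nu\sum_{W\in\mathcal W_\nu}(G_{\nu+1}-G_\nu)1_W ,
$$
and each summand has mean zero and is bounded by $6\cdot2^\nu$. Collecting the terms with the same $W$, we get $f=\sum_Wc_Wa_W$, where $c_W=6\sum_{\nu:\,W\in\mathcal W_\nu}2^\nu$, $|a_W|\le1_W$ and $\int a_W\,du=0$. Moreover
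$$
\sum_Wc_W1_W\lesssim\mathsf M_uf,\qquad\sum_W|W|\,\|c_W\|_p^p\lesssim\sum_\nu2^{\nu p}\,|\{\mathsf M_uf>2^\nu\}|\lesssim\|f\|_p^p .
$$
With $f_l=\sum_{|W|=2^l}c_Wa_W$, we have, with convergence in $L^2$,
$$
m(\sqrt L)f=\sum_{s\in\mathbb Z}\ \sum_{j\ge\max(s,0)}2^{-j\beta}m_j(\sqrt L)f_{j+s}+\sum_{j\ge0}2^{-j\beta}m_j(\sqrt L)\sum_{l>2j}f_l .
$$
By (5.1), the first double sum has $L^p$-norm $O(\|f\|_p)$.

In the second, $|\sum_{l>2j}f_l|$ is dominated by $\sum_{|W|>4^j}c_W1_W$. This function is $O(\mathsf M_uf)$ and is constant on dyadic intervals of length $4^j$. So (5.1), with $s=j$ and a single non-zero term, bounds the $j$-th summand by $C2^{-\varepsilon j}\|f\|_p$. This proves (i).

(ii) Write $(1-\xi^2)_+^\delta=\phi_0(\xi^2)+m(\xi)$, with $\phi_0\in C_c^\infty(\mathbb R)$ and $m$ supported in $[\frac12,1]$. The operator $\phi_0(L)$ has a Schwartz kernel [Hu]. We can arrange that $|\hat m(t)|\lesssim\langle t\rangle^{-1-\delta}$, so that $m\in B_{2,\infty}^{\delta+1/2}$. Sufficiency follows from (i).

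For necessity, suppose that $(1-L)_+^\delta$ is bounded on $L^p$. For large $R$, let $F(\xi)=\int\phi(s)e^{iRs(\xi-1)}ds$. In terms of Weyl's fractional derivative,
$$
F(\xi)=c\int_0^\infty(\tau-\xi)_+^\delta\,F^{(\delta+1)}(\tau)\,d\tau\qquad(\xi\ge0).
$$
Here $F^{(\delta+1)}(\tau)$ is $R^{\delta+1}$ times a fixed Schwartz function of $R(\tau-1)$. By dilation invariance, $\|F(L)\|_{L^p\to L^p}\lesssim R^\delta$.

Let $f$ be the kernel of $e^{-L}\chi(RD)$, where $\chi$ has small support and $\chi(0)=1$. By Lemma 1.1, $\|f\|_p\lesssim R^{-1/p'}$. By (1.3),
$$
F(L)f(Rz,R^2u)=R^{-n-1}\iint e^{iR(-s+\omega u-\frac14|z|^2\omega\cot s\omega)}\,b_R\,ds\,d\omega .
$$
As $R\to\infty$, the amplitude $b_R$ converges in $C_c^\infty$, locally uniformly in $z$, to a function that does not vanish at $(s,\omega)=(1,0)$. For $|z|=2$ and $u=0$, this is the only critical point of the phase, and the Hessian there is $\operatorname{diag}(-2,\frac23)$.

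By stationary phase, $|F(L)f|\gtrsim R^{-n-2}$ on a set of measure $\gtrsim R^{2n+2}$. Hence
$$
R^\delta\gtrsim R^{-n-2+\frac{2n+2}p+\frac1{p'}}=R^{\beta-\frac12}.\qquad∎
$$

## 6. Spectral multipliers of $\Delta_1$

Let
$$
\vartheta_\pm(\xi)=\Big(\xi^2+\frac n2\pm\sqrt{\xi^2+\frac{n^2}4}\Big)^{1/2}.
$$
Formula (6.1) of [MPR1] expresses $m(\sqrt{\Delta_1})$ as a sum of five terms. Each is one of the scalar operators
$$
m(\sqrt{\Delta_0}),\qquad m(\sqrt{\Delta_0\pm iT}),\qquad(m\circ\vartheta_\pm)(\sqrt{\Delta_0}),
$$
composed with operators independent of $m$. The latter are shown, in the proof of Theorem 6.8 there, to be bounded on $L^p$ for $1<p<\infty$. So are $\mathcal R=d\Delta_0^{-1/2}$ and $\mathcal R^*$, and $m(\sqrt{\Delta_0})=\mathcal R^*m(\sqrt{\Delta_1})\mathcal R$.

**Theorem 6.1.** *Let $n\ge2$, $1<p<p_n$ and $\beta=(2n+1)(\frac1p-\frac12)$. On $L^p\Lambda^1(H_n)$,*
$$
\|m(\sqrt{\Delta_1})\|\lesssim\|m\|_{\mathcal M_p}+\sum_\pm\|m\circ\vartheta_\pm\|_{\mathcal M_p},\qquad\|m\|_{\mathcal M_p}\lesssim\sup_{\tau>0}\|m(\tau\sqrt{\Delta_1})\| .
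$$
*In particular, $m(\sqrt{\Delta_1})$ is bounded on $L^p\Lambda^1(H_n)$ whenever $\sup_\tau\|\phi\,m(\tau\cdot)\|_{B^\beta_{2,p}}<\infty$.*

*Proof.* The two inequalities follow from Theorem 4.3 with $\alpha=0,\pm1$. By Hölder's inequality, the Besov condition implies $\|m\|_{\mathcal M_p}<\infty$. It remains to check that this condition passes from $m$ to $m\circ\vartheta_\pm$.

The maps $\xi\mapsto\vartheta_-(\tau\xi)/\tau$ for $\tau>0$, and $\xi\mapsto\vartheta_+(\tau\xi)/\tau$ for $\tau\ge1$, are bounded in $C^\infty[\frac12,2]$. Their values and first derivatives are bounded below. Composition with them therefore preserves local Besov norms uniformly.

For $\tau\le1$ we have $\vartheta_+(\tau\xi)=\sqrt n+\tau^2\omega_\tau(\xi)$, where the maps $\omega_\tau$ have the same properties. The operator $g\mapsto\phi\cdot g(\sqrt n+\tau^2\omega_\tau)$ is uniformly bounded on the Sobolev space $H^k$ for every integer $k\ge1$. This follows from $\|g\|_\infty\lesssim\|g\|_{H^1}$ and a change of variable in the derivatives. Since $\beta>1$, real interpolation gives the bound on $B_{2,p}^\beta$. ∎
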